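\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\DT}{\mathfrak D_t}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathcal E}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up rates and rigidity of energy concentration]{Blow-up rates and rigidity of energy concentration in free-boundary Euler flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study general smooth solutions of the three-dimensional incompressible free-boundary Euler equations up to a singular time $T$, under a uniform interior cone condition on the fluid. For potential flows without surface tension nothing else is assumed. Bounded vorticity and surface tension with time-integrable curvature are also admitted. We prove that the velocity potential is $O((T-t)^{-1/5})$ and that the free surface converges at the rate $(T-t)^{2/5}$. Both exponents are attained by Rayleigh's collapsing cavity. The set where the potential blows up has Hausdorff dimension at most one. This bound is sharp, and the set carries all energy that concentrates on points or curves. For axisymmetric flows without swirl, energy concentrates on a circle only if cavities collapse onto it. Whatever their shape, their cross-sectional area is then asymptotic to an explicit multiple of $(T-t)|\log(T-t)|^{-1/2}$. Thus the mechanism and the law found in the examples of Luo and Yang are the only possible ones in this class. The proofs rest on a monotonicity formula which shows that kinetic energy moves towards larger values of the potential.
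\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{The equations and the main result}

Let $\Omega_t\subset\R^3$ be a smooth bounded connected domain filled by an ideal fluid. It may have any topology and any finite number of cavities. For a surface tension $\sigma\ge0$, the motion is governed by
\begin{equation}\label{euler}
\begin{cases}
\partial_tv+(v\cdot\nabla)v+\nabla p=0,\quad \nabla\cdot v=0,&x\in\Omega_t,\\
p=\sigma\mathcal H,\quad \mathcal V_{\partial\Omega_t}=v\cdot n,&x\in\partial\Omega_t,
\end{cases}
\end{equation}
where $n$ is the outward normal, $\mathcal H=\operatorname{div}_{\partial\Omega_t}n$, and $\mathcal V_{\partial\Omega_t}$ is the speed of the surface along $n$. We consider a solution that is smooth on $[0,T)$, with $T<\infty$.

Luo and Yang \cite{LY1,LY2} recently constructed solutions in which a nearly circular tubular cavity shrinks onto a circle and a positive amount of kinetic energy concentrates there. Their examples raise three questions about general solutions. How fast can a singularity form? On how large a set can energy concentrate in this way? Are the collapse of a cavity and its logarithmic law forced by the concentration, or are they features of the construction? We address these questions without assuming any rate or profile for the solution.

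Write $e=\frac12|v|^2$ and $\omega=\nabla\times v$. Let
\[
V=\nabla\times(-\Delta)^{-1}(\one_{\Omega_t}\omega)
\]
be the Biot--Savart field, and let $P$ be the harmonic extension of $\sigma\mathcal H$ to $\Omega_t$. Our hypotheses are the following.
\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=*]
\item There are $r_0\in(0,1]$ and $\theta_0\in(0,\pi/2)$ such that, for every $t<T$, each $x\in\overline{\Omega_t}$ is the vertex of a cone
\[
\mathcal C(x)=\{x+s\xi:\ 0<s<r_0,\ |\xi|=1,\ \xi\cdot\xi_{x,t}>\cos\theta_0\}\subset\Omega_t,\qquad |\xi_{x,t}|=1 .
\]
\item The vorticity is bounded on $[0,T)$ and tangent to $\partial\Omega_t$, and $v-V$ is a gradient at $t=0$.
\item $\int_0^T\bigl(\|P\|_{L^\infty(\Omega_t)}+\|\nabla P\|_{L^2(\Omega_t)}\bigr)\,dt<\infty$.
\end{enumerate}
For potential flows with $\sigma=0$, (H2) and (H3) hold automatically. Condition (H1) is one-sided. It allows self-intersection at time $T$, unbounded curvature, the formation of corners, and cavities shrinking to sets of any dimension. It rules out liquid jets and sheets that become arbitrarily thin.

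Under these hypotheses $v=\nabla\Phi+V$ with $\Phi$ harmonic. We normalize $\Phi$ as in Lemma~\ref{structure}, so that $\Phi\ge1$ and its mean stays bounded. The \emph{singular set} of the potential is
\[
S=\{x\in\R^3:\Phi^*(x)=\infty\},\qquad
\Phi^*(x)=\sup_{t<T}\ \sup_{r>0}\ r^{-3}\int_{B_r(x)\cap\Omega_t}\Phi\,dy .
\]
Fix a smooth nondecreasing function $\beta$ with $\beta=0$ on $(-\infty,2]$ and $\beta=1$ on $[3,\infty)$. The \emph{energy measure} $\E$, and its part $\E_\infty$ at infinite potential, are the weak limits
\begin{equation}\label{measures}
\E=\lim_{t\uparrow T}\one_{\Omega_t}e\,dx,\qquad
\E_\lambda=\lim_{t\uparrow T}\one_{\Omega_t}\beta(\Phi/\lambda)\,e\,dx,\qquad
\E_\infty=\lim_{\lambda\to\infty}\E_\lambda .
\end{equation}

For axisymmetric flows we use cylindrical coordinates $(\rho,\phi,z)$ and denote the meridional section by $D(t)$. Given $c=(R_*,Z_*)$ with $R_*>0$, let $\gamma_*$ be the circle obtained by rotating $c$, and let $L_*=2\pi R_*$. By part (i) below, each component of $\partial\Omega_t$ has a limit set at time $T$. We call $\gamma_*$ a \emph{collapse circle} if it meets at least one of these limit sets, and every limit set that it meets equals $\gamma_*$. The corresponding components bound cavities. Let $A(t)$ be the total area of their meridional sections.

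\begin{theorem}\label{main}
Let a smooth solution of \eqref{euler} on $[0,T)$ satisfy \textup{(H1)--(H3)}.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item There is a constant $C$ such that, for all $t<T$ and all fluid particles $X(t)$ on the free surface,
\begin{equation}\label{rates}
\sup_{\Omega_t}\Phi\le C(T-t)^{-1/5},\qquad |X(t)-X(T)|\le C(T-t)^{2/5},
\end{equation}
where $X(T)=\lim_{t\uparrow T}X(t)$ exists. The limits \eqref{measures} exist as well.
\item The set $S$ has Hausdorff dimension at most one, and $\E_\infty(\R^3\setminus S)=0$. The measures $\E$ and $\E_\infty$ agree on every point and on every rectifiable curve.
\item Suppose that the flow is axisymmetric without swirl and that $E_c:=\E(\gamma_*)>0$. Then $\gamma_*$ is a collapse circle, and
\begin{equation}\label{law}
A(t)\sim\Bigl(\frac{8\pi E_c}{L_*}\Bigr)^{1/2}\frac{T-t}{|\log(T-t)|^{1/2}}\qquad\text{as }t\uparrow T .
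\end{equation}
\item Conversely, if the flow is axisymmetric without swirl, $\omega=0$ and $\sigma=0$, then $\E(\gamma_*)>0$ for every collapse circle $\gamma_*$.
\end{enumerate}
\end{theorem}

\begin{remark}
Both exponents in \eqref{rates} are sharp. Consider a spherical shell $a(t)<|x|<b(t)$ with $\sigma=0$ and $v=-qx/|x|^3$, $q=-a^2\dot a>0$, as in Rayleigh's problem \cite{Ra}. Conservation of the energy $2\pi q^2(a^{-1}-b^{-1})$ gives $a\asymp(T-t)^{2/5}$ and $\sup\Phi\asymp q/a\asymp(T-t)^{-1/5}$. In the sense of \eqref{rates}, no singularity in our class is faster than this one.
\end{remark}

\begin{remark}
The solutions of \cite{LY2} satisfy (H1)--(H3). Indeed, their outer surface converges smoothly, and the inner meridian, rescaled by its mean radius $a(t)$, converges smoothly to a circle. Hence (H1) holds and $\|P\|_\infty+\|\nabla P\|_2\le C/a(t)$, which is integrable. Their vorticity is bounded and azimuthal, and the circulation around the cavity vanishes, which gives (H2). For these solutions $\E$ restricted to $\gamma_*$ is a positive multiple of arclength, so the dimension bound in (ii) is attained. With $A=\pi a^2$, formula \eqref{law} is their radius law, including its constant. Part (iii) derives this law with no assumption on the number of cavities and no assumption on their shape beyond (H1) and (H3).
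\end{remark}

\begin{remark}
The theorem leaves two questions open. We do not know whether (H1) can be removed. We also do not prove that $\E-\E_\infty$ is absolutely continuous. This part of the energy charges no point and no rectifiable curve, but a diffuse defect with bounded potential is not excluded here.
\end{remark}

\subsection{Related work}

Splash and splat singularities were constructed by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG} and by Coutand and Shkoller \cite{CS}. In those solutions the velocity remains bounded. The continuation criteria of Ginsberg \cite{Gi}, Ifrim, Pineau, Tataru and Taylor \cite{IPTT}, and Hao, Luo and Yang \cite{HLY} identify norms that must diverge when a solution breaks down. Theorem~\ref{main} is complementary: it bounds the solution from above while those norms diverge.

The closest earlier results are the constructions \cite{LY1,LY2}. A logarithmically corrected square-root law appears earlier in the formal analysis of slender cavities, for instance in \cite{Go}. We use no estimate from these papers.

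For flows without a free surface, the energy measure was studied by Shvydkoy \cite{Sh} and by Leslie and Shvydkoy \cite{LS}. Chae and Wolf \cite{CW} excluded atoms for Type I solutions of the Euler equations. These results assume bounds on the velocity beyond finite energy. In the potential case of Theorem~\ref{main}, the only hypothesis is geometric, and the rate \eqref{rates} is a conclusion. Part (ii) is in the spirit of the theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}, although it concerns boundedness of the potential rather than smoothness. Its proof uses an iteration of De Giorgi type with measure data, as in Kilpel\"ainen and Mal\'y \cite{KM}.

The positivity of the pressure in potential flow goes back at least to Bouligand \cite{Bo}. Virial identities for water waves are due to Benjamin and Olver \cite{BO}; see also Alazard and Zuily \cite{AZ}. A Morawetz inequality for small waves was proved by Alazard, Ifrim and Tataru \cite{AIT}. Our main identity \eqref{mono} differs from these in that its weight is a function of the potential itself. We have not found it in the literature.

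\subsection{Proof strategy}

We describe the argument for $\omega=0$ and $\sigma=0$. Then $\partial_t\Phi+e+p=0$ in Bernoulli's normalization, and $p\ge0$.

\step{Step 1. Monotonicity.}
For every function $g$,
\begin{equation}\label{mono}
\frac d{dt}\int_{\Omega_t}g(\Phi)\,e\,dx=\int_{\Omega_t}g'(\Phi)\,e\,(e+p)\,dx .
\end{equation}
This requires no geometric hypothesis. For nondecreasing $g$ the right side is nonnegative, so energy only moves to higher potential. Taking $g$ bounded gives a space-time estimate for $|v|^4$ on sublevel sets of $\Phi$.

\step{Step 2. The rate.}
The potential increases along boundary particles, so a high peak of $\Phi$ persists until time $T$. By the cone condition the peak is narrow, and it uses up the $L^4$ bound at a definite rate. This limits the remaining time.

\step{Step 3. The singular set.}
The right side of \eqref{mono} defines a finite measure. At points where its mass on small balls is $O(r^{1+\alpha})$, an iteration bounds the averages of $\Phi$. A flux estimate shows that energy at high potential cannot reach such points.

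\step{Step 4. Concentration on a circle.}
Energy that reaches a circle must cross every dyadic annulus around its meridional trace. If a boundary curve that does not collapse also crosses these annuli, the polar angle is single-valued in the fluid there. It provides a test field that bounds the pressure. Crossing $n$ annuli then costs of order $n$ in the estimate of Step 1, while only $O(\sqrt n)$ is available. Hence the boundary must collapse. The same estimate shows that the core of the collapse holds a negligible share of the energy, which gives \eqref{law}.

\step{Organization of the paper.}
Section~\ref{s2} derives the monotonicity estimate, with vorticity and surface tension, and proves part (i). Section~\ref{s3} proves part (ii). Section~\ref{s4} proves parts (iii) and (iv).

\section{The potential and the monotonicity estimate}\label{s2}

Spatial integrals and suprema are restricted to $\Omega_t$, and $\iint$ without limits denotes integration over the fluid region for $0\le t<T$. Constants may depend on the solution but not on $t$. The volume $|\Omega_t|$ is constant, and $\int e\le C$ by conservation of kinetic plus surface energy. We write
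\[
\DT=\partial_t+v\cdot\nabla,\qquad f=e+1,\qquad p_0=p-P .
\]

Let $\mathcal C_r(x)=\mathcal C(x)\cap B_r(x)$ for $r\le r_0$. This set is convex and has volume $c_0r^3$. By \cite[Lemma~7.16]{GT} and H\"older's inequality, if $F$ is Lipschitz and $Z\subset\mathcal C_r(x)$ has at least half this volume, then
\begin{equation}\label{cone}
\Bigl|F(x)-\frac1{|Z|}\int_ZF\Bigr|\le C\int_{\mathcal C_r(x)}\frac{|\nabla F(y)|}{|x-y|^2}\,dy\le Cr^{1/4}\|\nabla F\|_{L^4(\mathcal C_r(x))}.
\end{equation}
With $r=r_0$, the Hardy--Littlewood--Sobolev inequality gives
\begin{equation}\label{sobolev}
\|F\|_{L^6(\Omega_t)}\le C\bigl(\|F\|_{L^1(\Omega_t)}+\|\nabla F\|_{L^2(\Omega_t)}\bigr).
\end{equation}

We have $\DT e=-v\cdot\nabla p_0-v\cdot\nabla P$, and $p_0=0$ on $\partial\Omega_t$. Integrating by parts, we obtain for every $C^1$ function $\Phi$ and every smooth weight $g(\lambda,x)$
\begin{equation}\label{weighted}
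\begin{gathered}
\frac d{dt}\int g(\Phi,x)\,e=\int\Bigl(g_\lambda J+(e+p_0)\,v\cdot\nabla_xg-g\,v\cdot\nabla P\Bigr),\\
J=e\,\partial_t\Phi+(e+p_0)\,v\cdot\nabla\Phi .
\end{gathered}
\end{equation}
In the setting of \eqref{mono} we have $J=-e(e+p)+2e(e+p)$, which proves that identity.

\subsection{The velocity decomposition}

\begin{lemma}\label{structure}
We have $|V|\le C$ and $p_0\ge-C$. There are a harmonic function $\Phi$ with $v=\nabla\Phi+V$ and a function $\kappa\in L^1(0,T)$ with $\kappa\ge1+\|\nabla P\|_2$ such that $h=-\partial_t\Phi$ satisfies
\begin{gather}
\Phi\ge1,\qquad \|\Phi\|_{L^6(\Omega_t)}+\|\nabla\Phi\|_{L^2(\Omega_t)}\le C,\label{a}\\
h\ge f,\qquad |e+p_0|\le h,\qquad 0\le h-e-p_0\le2\kappa,\label{b}\\
\DT\Phi\le3e-\tfrac12h\ \text{ in }\Omega_t,\qquad \DT\Phi\ge\tfrac12e-3\kappa\ \text{ on }\partial\Omega_t .\label{c}
\end{gather}
\end{lemma}

\begin{proof}
The bound on $V$ follows from (H2) and the fixed volume. Since $\Delta p_0=-\operatorname{tr}(\nabla v)^2\le\frac12|\omega|^2$, comparison with the Newtonian potential of $\Omega_t$ gives $p_0\ge-C$.

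\step{Step 1. Bernoulli's equation.}
Let $\bar\omega=\one_{\Omega_t}\omega$. Because $\omega\cdot n=0$, we have $\nabla\cdot\bar\omega=0$ and $\partial_t\bar\omega=\nabla\times(v\times\bar\omega)$ in distributions on $\R^3$. Hence $\nabla\times V=\bar\omega$ and
\[
\partial_tV=v\times\bar\omega+\nabla R,\qquad R=\nabla\cdot(-\Delta)^{-1}(v\times\bar\omega).
\]
Subtracting this from $\partial_tv=v\times\omega-\nabla(e+p)$ shows that the form $(v-V)\cdot dx-(e+p+R)\,dt$ is closed on the fluid region. That region retracts onto $\Omega_0$, where the form is exact by (H2). Thus there is $\Phi^0$ with
\begin{equation}\label{bernoulli}
\nabla\Phi^0=v-V,\qquad \partial_t\Phi^0=-(e+p_0+P+R).
\end{equation}
The kernel defining $R$ is $O(|x-y|^{-2})$, so
\[
\|R\|_{L^2(\Omega_t)}\le C,\qquad \|R\|_\infty\le C\|v\|_{L^{10/3}} .
\]

\step{Step 2. Integrability in time.}
The norm $\|x\|_{L^2(\Omega_t)}$ is bounded, since its time derivative is at most $\|v\|_2$. The virial identity
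\[
\frac d{dt}\int x\cdot v=\int(2e+3p_0-x\cdot\nabla P),
\]
together with (H3) and $p_0\ge-C$, gives $\iint|p_0|<\infty$. Therefore $\DT\Phi^0=e-v\cdot V-p_0-P-R$ is integrable, and $\|\Phi^0\|_1\le C$. By \eqref{sobolev}, $\|\Phi^0\|_6\le C$.

For $\Phi^0$, the quantity $J$ in \eqref{weighted} is
\[
J=(e+p_0)(e-v\cdot V)-e(P+R)\ge\tfrac18e^2-C(1+|p_0|+R^2)-e\|P\|_\infty .
\]
To check this, note that both factors in the first product are at least $e/2$ when $e$ is large. Apply \eqref{weighted} with a bounded $g(\lambda)$ such that $g'=(1+|\lambda|)^{-6/5}$. We get $\iint|v|^4(1+|\Phi^0|)^{-6/5}<\infty$. Since
\[
\int|v|^{10/3}\le\Bigl(\int|v|^4(1+|\Phi^0|)^{-6/5}\Bigr)^{5/6}\Bigl(\int(1+|\Phi^0|)^6\Bigr)^{1/6},
\]
it follows that $\|R\|_\infty\in L^1(0,T)$.

\step{Step 3. Normalization.}
For large constants $K$ and $K'$, set
\[
\kappa=K+\|P\|_\infty+\|R\|_\infty+\|\nabla P\|_2,\qquad \Phi=\Phi^0-\int_0^t\kappa+K' .
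\]
Then $h-e-p_0=P+R+\kappa\in[K,2\kappa]$, which gives \eqref{b} and $h\ge K/2$. Moreover
\[
\DT\Phi=2e-v\cdot V-h,\qquad |v\cdot V|\le\tfrac12e+C .
\]
This gives \eqref{c}, because $h\le e+2\kappa$ on the boundary. The minimum of $\Phi$ is attained on the boundary, so by \eqref{c} it decreases by at most $3\|\kappa\|_{L^1}$. A large $K'$ gives \eqref{a}.
\end{proof}

We shall often use the consequence $e^2+|v|^4+|\nabla\Phi|^4\le Chf$ of \eqref{b}.

\subsection{Weighted estimates}

\begin{lemma}\label{estimates}
Let $G\ge0$ be nondecreasing and locally Lipschitz, and let $\eta(x)\ge0$ be smooth. Then
\begin{equation}\label{volume}
\frac d{dt}\int\eta\,G(\Phi)+\frac12\int\eta\,G'(\Phi)\,h\le3\int\eta\,G'(\Phi)\,e+\int G(\Phi)|v||\nabla\eta| .
\end{equation}
For every smooth $g(\lambda,x)\ge0$,
\begin{equation}\label{local}
\Bigl|\frac d{dt}\int g(\Phi,x)\,e\Bigr|\le\int\Bigl(C|g_\lambda|(h+\kappa)f+h|v||\nabla_xg|+g|v||\nabla P|\Bigr).
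\end{equation}
Finally, for all $\lambda\ge1$,
\begin{equation}\label{morawetz}
\iint_{\{\Phi\le\lambda\}}hf\le C\lambda,\qquad\qquad \iint hf\,\Phi^{-6/5}\le C .
\end{equation}
\end{lemma}

\begin{proof}
Inequality \eqref{volume} follows from \eqref{c}. With $\eta=1$ and $G(\Phi)=\Phi$ it gives $\iint h\le C$. Put $b=h-e-p_0\in[0,2\kappa]$. Then
\[
J=he-h\,v\cdot V-b\,(2e-v\cdot V),\qquad\text{so}\qquad |J-he|\le\tfrac12he+Ch+C\kappa f .
\]
With \eqref{weighted} and \eqref{b}, this proves \eqref{local}. The functions $h$, $\kappa f$ and $|v||\nabla P|$ are integrable in space and time. Hence \eqref{weighted} gives, for nondecreasing $g=g(\lambda)$,
\[
\iint g'(\Phi)\,hf\le C\bigl(\|g\|_\infty+\|g'\|_\infty\bigr).
\]
Both bounds in \eqref{morawetz} follow.
\end{proof}

\subsection{The blow-up rate}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(i)}]
Suppose that $\max\Phi(s)=4\lambda$, with $\lambda$ large. The maximum is attained at a boundary particle $X(s)$. By \eqref{c}, we have $\Phi(t,X(t))\ge2\lambda$ for all $t\ge s$.

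By \eqref{a}, the set $\{\Phi>\lambda\}$ has volume at most $C\lambda^{-6}$. For $r=C_1\lambda^{-2}$ with $C_1$ large, the function $F=\min\{(\Phi-\lambda)_+,\lambda\}$ therefore vanishes on half of $\mathcal C_r(X(t))$. It equals $\lambda$ at the vertex. By \eqref{cone},
\[
\lambda^4\le Cr\int_{\{\Phi\le2\lambda\}}hf\qquad\text{for }s\le t<T .
\]
Integrating in time and using \eqref{morawetz}, we find $(T-s)\lambda^6\le C\lambda$. This is the first bound in \eqref{rates}.

For every boundary particle, \eqref{c} gives
\begin{equation}\label{action}
\int_s^t|\dot X|^2\le4\bigl(\Phi(t,X(t))-\Phi(s,X(s))\bigr)+C .
\end{equation}
On the interval $[T-\tau,T-\tau/2]$ the particle thus moves by at most $C(\tau\cdot\tau^{-1/5})^{1/2}=C\tau^{2/5}$. Summation over dyadic intervals gives the second bound. In particular the domains stay in a fixed ball.

Inequality \eqref{volume} with $\eta=1$ and $G=\Phi^{11/5}$ gives
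\[
\iint h\,\Phi^{6/5}\le C+C\int_0^T(T-t)^{-6/25}\,dt<\infty .
\]
By \eqref{morawetz} and the Cauchy--Schwarz inequality, $\iint h|v|<\infty$. So for a test function $\chi$, the right side of \eqref{local} is integrable in time when $g=\chi(x)$ or $g=\beta(\Phi/\lambda)\chi(x)$. Hence $\E$ and $\E_\lambda$ exist. The measures $\E_\lambda$ decrease with $\lambda$, so $\E_\infty$ exists too.
\end{proof}

\section{The singular set}\label{s3}

Define a finite measure on the fluid region, and its spatial projection, by
\[
dM=hf\,\Phi^{-6/5}\,dx\,dt,\qquad m(E)=M(E\times[0,T)).
\]
For $\lambda\ge1$ put $F_\lambda=(\Phi^{7/10}-\lambda^{7/10})_+$, so that $|\nabla F_\lambda|^4\le Chf\Phi^{-6/5}$. By \eqref{cone}, at each time and for $r\le r_0$,
\begin{equation}\label{morrey}
|\{\Phi>\lambda\}\cap B_{2r}(x_0)|\le\tfrac12c_0r^3\quad\Longrightarrow\quad
\sup_{B_r(x_0)}F_\lambda^4\le Cr\int_{B_{2r}(x_0)}hf\,\Phi^{-6/5}.
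\end{equation}

\subsection{A criterion for bounded potential}

\begin{lemma}\label{criterion}
If $m(B_r(x_0))=O(r^{1+\alpha})$ as $r\downarrow0$ for some $\alpha>0$, then $x_0\notin S$.
\end{lemma}

\begin{proof}
All balls are centred at $x_0$. Let $r_j=4^{-j}r_0$. We construct a bounded increasing sequence $\lambda_j\ge\max\Phi(0)$ such that
\begin{equation}\label{induction}
|\{\Phi>\lambda_j\}\cap B_{2r_j}|\le\tfrac12c_0r_j^3\qquad\text{for all }t<T .
\end{equation}
For $j=0$ this follows from \eqref{a} if $\lambda_0$ is large. Assume \eqref{induction} and write $r=r_j$ and $\lambda=\lambda_j$. The constants below do not depend on $j$. Set
\[
U(t)=\sup_{B_r}F_\lambda,\qquad N(t)=\int_{B_{2r}}hf\,\Phi^{-6/5},
\]
with $U=0$ if the ball contains no fluid. By \eqref{morrey} and the hypothesis,
\begin{equation}\label{UN}
U^4\le CrN,\qquad \int_0^TN\,dt\le Cr^{1+\alpha}.
\end{equation}
On $B_r\cap\{\Phi>\lambda\}$ we have
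\[
\Phi^{3/5}\le\lambda(1+U),\qquad \Phi-\lambda\le2\Phi^{3/10}U,\qquad |v|\le C\Phi^{3/10}(hf\Phi^{-6/5})^{1/4}.
\]
Let $\eta$ be a cutoff supported in $B_r$, with $\eta=1$ on $B_{r/2}$ and $|\nabla\eta|\le C/r$. Put $y(t)=\int\eta\,(\Phi-\lambda)_+$. Then \eqref{volume}, H\"older's inequality and \eqref{UN} give
\[
y'\le C\lambda(1+U)\bigl(r^{3/2}N^{1/2}+r^{5/4}UN^{1/4}\bigr)\le C\lambda(1+U)\,r^{3/2}N^{1/2}.
\]

Fix $t<T$. If $t<r^2$, take $s=0$, where $y(s)=0$. Otherwise \eqref{UN} provides $s\in[t-r^2,t]$ with $U(s)\le Cr^{\alpha/4}$, and then $y(s)\le C\lambda r^{3+\alpha/4}$. In both cases $\int_s^t(1+U)^2\le Cr^2$. The Cauchy--Schwarz inequality therefore gives $y(t)-y(s)\le C\lambda r^{3+\alpha/2}$. Thus
\begin{equation}\label{average}
\int_{B_{2r_{j+1}}}(\Phi-\lambda_j)_+\le C\lambda_jr_j^{3+\alpha/4}\qquad\text{for all }t<T .
\end{equation}
By Chebyshev's inequality, \eqref{induction} holds for $j+1$ with $\lambda_{j+1}=\lambda_j(1+Kr_j^{\alpha/4})$, where $K$ is a large constant independent of $j$. This sequence is bounded. So \eqref{average} bounds the averages of $\Phi$ on small balls, and \eqref{a} bounds them on large ones.
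\end{proof}

\subsection{The location of the concentrated energy}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(ii)}]
Since $m$ is finite, the Vitali covering lemma shows that the set where $\limsup_{r\downarrow0}r^{-1-\alpha}m(B_r(x))=\infty$ is $\mathcal H^{1+\alpha}$-null. By Lemma~\ref{criterion}, $\dim_HS\le1$.

In the rest of the proof, $U_\delta$ is the $\delta$-neighbourhood of a closed set $K$. We use smooth cutoffs $\chi$ and $\eta$ with gradients $O(1/\delta)$. The first equals one on $U_\delta$ and is supported in $U_{2\delta}$. The second equals one on $U_{2\delta}$ and is supported in $U_{3\delta}$.

\step{Step 1. The measure $\E_\infty$ is carried by $S$.}
Let $K=\{\Phi^*\le\Lambda\}$, which is closed. Choose $\lambda\ge\max\{\max\Phi(0),\Lambda,16\Lambda/c_0\}$. It suffices to prove $\E_\lambda(K)=0$.

We have $\Phi\le\Lambda$ on $K\cap\Omega_t$. Hence the space-time sets
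\[
W_\delta=\{(x,t):x\in U_\delta\cap\Omega_t,\ \Phi>2\lambda\}
\]
decrease to the empty set as $\delta\downarrow0$. Apply \eqref{local} with $g=\beta(\Phi/\lambda)\chi$, which vanishes at $t=0$. The first and third terms on its right side have space-time integrals that tend to zero with $\delta$, by dominated convergence. Therefore
\begin{equation}\label{flux}
\E_\lambda(K)\le o(1)+\frac C\delta\iint_{W_{2\delta}}h|v|
\le o(1)+C\,M(W_{2\delta})^{1/2}\Bigl(\delta^{-2}\iint_{W_{2\delta}}h\,\Phi^{6/5}\Bigr)^{1/2}.
\end{equation}
Since $M(W_{2\delta})\to0$, it remains to bound the last factor. Use \eqref{volume} with $G=(\Phi^{11/5}-(2\lambda)^{11/5})_+$, and then Young's inequality:
\begin{align*}
\delta^{-2}\iint_{W_{2\delta}}h\,\Phi^{6/5}
&\le C\iint_{W_{3\delta}}\bigl(\delta^{-2}\Phi^{6/5}e+\delta^{-3}\Phi^{11/5}|v|\bigr)\\
&\le C\,M(W_{3\delta})+C\delta^{-4}\iint_{W_{3\delta}}\Phi^{18/5}.
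\end{align*}
Cover $U_{3\delta}$ by balls $B_{4\delta}(x_i)$ with $\delta$-separated centres $x_i\in K$. By Chebyshev's inequality and the choice of $\lambda$, the hypothesis of \eqref{morrey} holds at each $x_i$. Also $\Phi^{14/5}\le CF_\lambda^4$ where $\Phi>2\lambda$. So at each time,
\[
\int_{B_{4\delta}(x_i)\cap\{\Phi>2\lambda\}}\Phi^{18/5}
\le C\sup_{B_{4\delta}(x_i)}F_\lambda^4\int_{B_{4\delta}(x_i)}\Phi
\le C\Lambda\,\delta^4\int_{B_{8\delta}(x_i)}hf\,\Phi^{-6/5}.
\]
The enlarged balls have bounded overlap. Summing over $i$ and integrating in time, we see that the last factor in \eqref{flux} is bounded. Thus $\E_\lambda(K)=0$.

\step{Step 2. Points and curves.}
Let $K$ be a point or a rectifiable curve, so that $|U_{3\delta}|\le C\delta^2$. Fix $\lambda\ge1$, and allow constants to depend on it. By \eqref{morawetz},
\[
M_\delta:=\int_{T-\delta^2}^T\int_{\{\Phi<3\lambda\}}hf\longrightarrow0\qquad\text{as }\delta\downarrow0 .
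\]
Let $g=(1-\beta(\Phi/\lambda))\chi$. Choose $s\in[T-\delta^2,T)$ at which $\int_{\{\Phi<3\lambda\}}hf\le\delta^{-2}M_\delta$. At this time $\int g\,e\le CM_\delta^{1/2}$ by the Cauchy--Schwarz inequality.

Inequality \eqref{volume} with $G=\min\{\Phi,3\lambda\}$ gives
\[
\int_s^T\int_{U_{2\delta}\cap\{\Phi<3\lambda\}}h\le C\delta^2,
\]
because $T-s\le\delta^2$ and $\int_{U_{3\delta}}|v|\le C\delta$. Hence $\int_s^T\int h|v||\nabla_xg|\le CM_\delta^{1/2}$. The other terms in \eqref{local} also have integrals over $[s,T)$ that tend to zero. We conclude that $(\E-\E_\lambda)(K)=0$ for every $\lambda$, and so $\E=\E_\infty$ on $K$.
\end{proof}

\section{Concentration on a circle}\label{s4}

The flow is now axisymmetric without swirl, so $\Phi$ is a function on $D(t)$. We identify the meridional plane with $\mathbb C$, and $B_r$ denotes the disc of radius $r$ about $c$. Integrals keep the volume element $2\pi\rho\,d\rho\,dz$. On $B_{5r_*}$, where $r_*=R_*/10$, it is comparable to area. We write
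\[
\tau=T-t,\qquad k=|\log\tau|,\qquad r_j=2^{-j},\qquad t_j=T-r_j^2,\qquad I_j=[t_j,t_{j+1}],
\]
and consider only small $\tau$ and large $j$.

Each point of $\overline{D(t)}\cap B_{4r_*}$ is the vertex of an open planar sector in $D(t)$, of fixed aperture and fixed radius $r_0'\le r_*$. To see this, choose in the cone of (H1) a direction $\xi$ whose meridional component $\bar\xi$ is bounded below. The balls $B_{\epsilon s}(x+s\xi)$ lie in the cone, for a fixed $\epsilon>0$ and small $s$. They project onto sets that contain the discs of radius $\epsilon s/2$ about $(\rho,z)+s\bar\xi$. On these sectors \eqref{cone} holds with the kernel $|x-y|^{-1}$, and with $r^{1/2}$ in place of $r^{1/4}$.

\subsection{A logarithmic bound}

\begin{lemma}\label{log}
We have $\Phi\le C\sqrt k$ on $B_{2r_*}$. Every boundary particle with $X(T)=c$ satisfies
\begin{equation}\label{logaction}
\int_0^t|\dot X|^2\le C\sqrt k,\qquad |X(t)-c|\le C\tau^{1/2}k^{1/4}.
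\end{equation}
Moreover, the quantities $\mathcal M_j=\int_{I_j}\int_{B_{2r_*}}hf$ satisfy
\begin{equation}\label{budget}
\sum_{j\le n}\mathcal M_j\le C\sqrt n .
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be the planar convolution of $|x|^{-1}$ with $|\nabla\Phi|\one_{D(t)\cap B_{5r_*}}$. The planar form of \eqref{cone} gives $\Phi\le C+CI$ on $B_{4r_*}$. By Trudinger's inequality for Riesz potentials \cite[Lemma~7.13]{GT}, there is $c_1>0$ such that $\{\Phi>\lambda\}\cap B_{4r_*}$ has area at most $Ce^{-2c_1\lambda^2}$.

Suppose that a boundary particle lies in $B_{3r_*}$ at a late time $s$, with $\Phi=4\lambda$ large. By \eqref{rates} it stays in $B_{7r_*/2}$. Repeat the proof of part (i) with sectors of radius $r=Ce^{-c_1\lambda^2}$. This gives $(T-s)\lambda^4r^{-2}\le C\lambda$, and hence $\lambda\le C|\log(T-s)|^{1/2}$.

The function $I$ is bounded in $H^1(B_{4r_*})$. So at each time there is a circle about $c$, of radius between $2r_*$ and $3r_*$, on which $I\le C$. The maximum principle inside this circle proves the first assertion. The bounds \eqref{logaction} follow from \eqref{action} as before, and \eqref{budget} follows from \eqref{morawetz}.
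\end{proof}

\subsection{Components that do not collapse}

\begin{proposition}\label{noatom}
If the limit set of some boundary component contains $\gamma_*$ and is not equal to it, then $\E(\gamma_*)=0$.
\end{proposition}

\begin{proof}
By \eqref{rates}, the meridian of this component converges uniformly to a nonconstant continuous curve through $c$. Fix $d<r_0'/4$. We can choose a material subarc $\Gamma_t$ of the meridian, running from a particle $b(t)$ to a particle $a(t)$, such that
\[
a(T)=c,\qquad b(T)\ne c,\qquad \Gamma_t\subset B_{2d}\ \text{ for late }t .
\]
Put $A_j=B_{2r_j}\setminus B_{r_j}$. Given a large $n$, set $\lambda=K\sqrt n$. By Lemma~\ref{log}, we may fix $K$ independently of $n$ so that $\Phi\le\lambda$ on $B_{2r_*}$ for $t\le t_{4n}$.

\step{Step 1. Choice of a scale.}
Let $\alpha_i=\int_{I_i}|\dot a|^2$ and $d_j=\sup_{t\ge t_j}|a(t)-c|$. Then $d_j\le r_j\sum_{l\ge0}2^{-l}\alpha_{j+l}^{1/2}$. By \eqref{logaction},
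\[
\sum_{j=n}^{2n}(d_j/r_j)^2\le2\sum_{l\ge0}2^{-l}\sum_{j=n}^{2n}\alpha_{j+l}\le C\sqrt n .
\]
Combine this with \eqref{budget} and \eqref{morawetz}, recalling that the annuli $A_j$ are disjoint. We find $j\in[n,2n]$ such that
\begin{equation}\label{good}
(d_j/r_j)^2+\mathcal M_j+\int_0^T\int_{A_j\cap\{\Phi\le\lambda\}}hf\le Cn^{-1/2}.
\end{equation}
Write $r=r_j$. Choose $s\in I_j$ with $\int_{B_{2r_*}}hf\le Cr^{-2}\mathcal M_j$ at time $s$. Then
\begin{equation}\label{start}
\int_{B_{2r}}e(s)\le Cn^{-1/4}.
\end{equation}

\step{Step 2. A bounded branch of the angle.}
Let $t\ge s$ and $x\in D(t)$ with $r/2<|x-c|<4r$. Denote by $\Theta(x,t)$ the increment of $\arg(\zeta-x)$ as $\zeta$ runs along $\Gamma_t$. It is continuous in $(x,t)$.

Extend the axis of the sector at $x$ to a half-line. Within distance $r_0'$ of $x$ it lies in $D(t)$, and beyond that distance it lies outside $B_{2d}$. So it misses $\Gamma_t$, and therefore $|\Theta|<2\pi$. Define
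\[
\vartheta=\Theta+\operatorname{Arg}\frac{c-x}{a(t)-x}+\operatorname{Arg}\frac{b(t)-x}{b(T)-c}.
\]
For large $n$ both quotients are close to one, by \eqref{good}. Thus $\vartheta$ is continuous, $|\vartheta|\le4\pi$, and
\[
\vartheta\equiv\arg(c-x)-\arg(b(T)-c)\pmod{2\pi}.
\]
Being a continuous branch of a smooth time-independent angle, $\vartheta$ is smooth up to the free surface and satisfies $\partial_t\vartheta=0$.

\step{Step 3. The pressure on the annulus.}
Let $\varphi\ge0$ be smooth, supported in $(1/2,4)$ and equal to one on $[1,2]$. Consider the axisymmetric meridional field
\[
Y=\frac\vartheta\rho\,\varphi\Bigl(\frac{|x-c|}r\Bigr)\frac{i(x-c)}{|x-c|}.
\]
As a field on $\Omega_t\subset\R^3$, it satisfies
\[
|Y|\le C,\qquad |\nabla Y|\le \frac Cr,\qquad \nabla\cdot Y=\frac{\varphi(|x-c|/r)}{\rho\,|x-c|}\ge0 .
\]
Since $p_0$ vanishes on the free surface,
\[
\frac d{dt}\int v\cdot Y=\int\bigl(v\cdot(v\cdot\nabla)Y+p_0\,\nabla\cdot Y-Y\cdot\nabla P\bigr).
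\]
The support of $Y$ has volume $O(r^2)$, so $|\int v\cdot Y|\le Cr$ and $|\int Y\cdot\nabla P|\le Cr\kappa$. Also $T-s\le r^2$. Integrating in time and using $p_0\ge-C$, we obtain $\int_s^T\int_{A_j}|p_0|\le Cr^2$. By \eqref{b},
\begin{equation}\label{drop}
\int_s^T\int_{A_j}h\le Cr^2 .
\end{equation}

\step{Step 4. The energy flux.}
By \eqref{good} and \eqref{drop},
\[
\frac1r\int_s^T\int_{A_j\cap\{\Phi\le\lambda\}}h|v|\le Cn^{-1/4}.
\]
For the higher levels, apply \eqref{volume} with $G=(\Phi^{11/5}-\lambda^{11/5})_+$ and a fixed cutoff that equals one on $B_{r_*}$ and is supported in $B_{2r_*}$. There $G$ vanishes for $t\le t_{4n}$, so Lemma~\ref{log} gives
\[
\iint_{B_{r_*}\cap\{\Phi>\lambda\}}h\,\Phi^{6/5}\le C\int_{t_{4n}}^Tk^{11/10}\,dt\le Cn^2r_{4n}^2 .
\]
By \eqref{morawetz} and the Cauchy--Schwarz inequality,
\[
\frac1r\iint_{A_j\cap\{\Phi>\lambda\}}h|v|\le\frac{Cn\,r_{4n}}{r_{2n}}=Cn4^{-n}.
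\]
Now use \eqref{local} on $[s,T)$ with a cutoff $g=\chi(x)$ that equals one on $B_r$ and is supported in $B_{2r}$. Together with \eqref{start}, these bounds give
\[
\E(\gamma_*)\le Cn^{-1/4}+Cn4^{-n}+C\int_{t_n}^T\kappa\,dt .
\]
The right side tends to zero as $n\to\infty$.
\end{proof}

\subsection{The collapse law}

Suppose that $\gamma_*$ is a collapse circle. Each component that converges to $\gamma_*$ encloses a volume tending to zero, so it bounds a cavity. Let $\mathcal K(t)$ be the union of the closed meridional sections of these cavities. There is $r_1\in(0,r_*)$ such that $B_{2r_1}\setminus\mathcal K(t)\subset D(t)$ for late $t$. Let $\mathcal T$ be the solid torus with section $B_{r_1}$.

Define $q(t)$ by requiring the total cavity volume to decrease at the rate $2\pi L_*q$. As $V$ is divergence free in $\R^3$, the inward flux of $\nabla\Phi$ through $\partial\mathcal T$ is also $2\pi L_*q$. Let $G_*$ solve
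\[
-\nabla\cdot(\rho\nabla G_*)=L_*\delta_c\ \text{ in }B_{r_1},\qquad G_*=0\ \text{ on }\partial B_{r_1}.
\]
Then $G_*=-\log|x-c|+O(1)$, and $\nabla G_*+(x-c)/|x-c|^2\in L^2$. Let $\Phi^o$ be the harmonic function in $\mathcal T$ that equals $\Phi$ on $\partial\mathcal T$. By \eqref{a} and interior estimates near $\partial\mathcal T$, it is bounded in $C^1$.

\begin{lemma}\label{far}
If $\mathcal K(t)\subset B_\ell$ and $4\ell\le|x-c|<r_1$, then $w=\Phi-\Phi^o-qG_*$ satisfies
\begin{equation}\label{expansion}
|w(x)|+|x-c||\nabla w(x)|\le\frac{C\ell}{|x-c|}.
\end{equation}
Moreover, for late times $t<t'<T$,
\begin{equation}\label{almost}
|q(t)|\le Ck(t)^{-1/2},\qquad q(t')\le q(t)+\frac C{k(t)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar\Phi$ be the mean of $\Phi$ on $B_{2\ell}\setminus B_\ell$. Let $\chi$ be a cutoff at scale $\ell$ that equals one near $\overline{B_\ell}$ and is supported in $B_{2\ell}$. The function
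\[
\nu=-\nabla\cdot\bigl(\rho\nabla[(1-\chi)(\Phi-\bar\Phi)]\bigr)
\]
is supported in this annulus and has planar integral $L_*q$. By Poincar\'e's inequality and \eqref{a}, $\|\nu\|_{L^1}\le C$. Outside $B_{2\ell}$, the difference $\Phi-\Phi^o$ is the Green potential of $\nu$ for the operator $-\nabla\cdot\rho\nabla$ on $B_{r_1}$. The standard bounds $|\nabla_y\mathcal G|\le C|x-y|^{-1}$ and $|\nabla_x\nabla_y\mathcal G|\le C|x-y|^{-2}$ for its Green function give \eqref{expansion}.

By \eqref{logaction} we may take $\ell=C\tau^{1/2}k^{1/4}$. On $B_{r_1}\setminus B_{4\ell}$, the norm $\|q\nabla G_*\|_2$ is bounded by \eqref{a} and \eqref{expansion}, while $\|\nabla G_*\|_2^2\asymp k$. This proves the first bound in \eqref{almost}.

The function $h$ is positive and harmonic, and the outward flux of $\nabla h$ through $\partial\mathcal T$ is $2\pi L_*q'$. The function $(k/4-G_*)_+$ is subharmonic in $\mathcal T$ and vanishes near the cavities. Green's identity for these two functions gives
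\[
\frac k4\cdot2\pi L_*q'\le\int_{\partial\mathcal T}h\,|\nabla G_*|\,dS .
\]
The right side is integrable in time, since $h=-\partial_t\Phi$ and $\Phi$ is bounded on $\partial\mathcal T$. This proves the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(iii)}]
If no limit set met $\gamma_*$, interior estimates would bound $v$ near $\gamma_*$, and $E_c$ would vanish. So Proposition~\ref{noatom} shows that $\gamma_*$ is a collapse circle. For each large $j$, choose $s_j\in I_j$ such that
\begin{equation}\label{sj}
\int_{B_{2r_*}}hf\le Cr_j^{-2}\mathcal M_j\qquad\text{at time }s_j .
\end{equation}

\step{Step 1. A smaller bound for the cavities.}
At time $s_j$ the cavities lie in $B_{\ell_j}$, where $\ell_j=Cr_jj^{1/4}$. Let $X$ be a particle on their boundary. The sector at $X(s_j)$ contains a point $y$ at distance $5\ell_j$ from its vertex, so $4\ell_j\le|y-c|\le6\ell_j$. By the planar form of \eqref{cone}, together with \eqref{sj} and \eqref{budget},
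\[
|\Phi(s_j,X(s_j))-\Phi(s_j,y)|\le C\bigl(\ell_j^2r_j^{-2}\mathcal M_j\bigr)^{1/4}\le Cj^{1/4}.
\]
Lemma~\ref{far} gives $\Phi(s_j,y)=q(s_j)\,j\log2+O(1)$. By \eqref{almost}, this quantity increases by at most a constant from $j$ to $j+1$. Hence \eqref{action} yields
\[
\int_{s_j}^{s_{j+1}}|\dot X|^2\le Cj^{1/4}.
\]
Summing the resulting displacements, we obtain $\mathcal K(s_j)\subset B_{\ell_j'}$ with $\ell_j'=Cr_jj^{1/8}$.

\step{Step 2. The core carries no energy.}
Call $j$ good if $\mathcal M_j\le j^{-7/16}$. By \eqref{budget}, at most $Cn^{15/16}$ indices below $n$ are not good. In particular the ratio of consecutive good indices tends to one. Put $\varrho_j=j^{1/16}\ell_j'$. For good $j$, \eqref{sj} gives
\[
\int_{B_{\varrho_j}}e(s_j)\le C\varrho_j\,r_j^{-1}\mathcal M_j^{1/2}\le Cj^{-1/32}.
\]

\step{Step 3. The flux.}
Fix $r<r_1$. At time $s_j$, on $B_r\setminus B_{\varrho_j}$, the expansion \eqref{expansion} with $\ell=\ell_j'$ gives
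\[
\|v-q\nabla G_*\|_2\le C(r+j^{-1/16}),\qquad \tfrac12\|\nabla G_*\|_2^2\sim\tfrac12\pi L_*k .
\]
Let $j\to\infty$ through good indices, and then let $r\downarrow0$. By Step 2 and the definition of $\E$,
\[
\tfrac12\pi L_*\,k(s_j)\,q(s_j)^2\longrightarrow E_c .
\]
If $q(s_j)$ were negative for a large good $j$, then \eqref{almost} would make $q$ negative at all later times. The cavity volume could not then tend to zero. Thus $q(s_j)>0$.

Every late time lies between the times $s_j$ of two consecutive good indices. Applying \eqref{almost} on both sides gives
\[
q(t)\sim\Bigl(\frac{2E_c}{\pi L_*k}\Bigr)^{1/2}\qquad\text{as }t\uparrow T .
\]
The cavity volume equals both $(1+o(1))L_*A(t)$ and $2\pi L_*\int_t^Tq$. Since $\int_t^Tk^{-1/2}\sim\tau k^{-1/2}$, we obtain \eqref{law}.
\end{proof}

\subsection{Collapse forces concentration}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(iv)}]
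Now $V=P=R=0$ and $p\ge0$. In this proof $\Phi$ denotes the potential $\Phi^0$ of \eqref{bernoulli}, which differs from the earlier one by a convergent function of time. It is nonincreasing in time at fixed points, and nondecreasing along boundary particles. By Lemma~\ref{far}, it converges locally uniformly on $\mathcal T\setminus\gamma_*$ to a function $\Phi_T$ that is harmonic in all of $\mathcal T$.

\step{Step 1. A particle above the terminal potential.}
Suppose that some particle $X$ on the collapsing cavities satisfies
\[
\lim_{t\uparrow T}\Phi(t,X(t))>\lambda>\Phi_T(c)
\]
for some $\lambda$. Choose $r<r_1$ with $\Phi_T<\lambda$ on $\overline{B_r}$. Choose a smooth nondecreasing $g$ with values in $[0,1]$ that is positive exactly on $(\lambda,\infty)$.

For late $t$, the function $g(\Phi)$ vanishes near $\partial B_r$, so \eqref{mono} holds with both integrals restricted to $B_r$. Thus $\int_{B_r}g(\Phi)e$ is nondecreasing. It is positive for late $t$, because $\Phi$ exceeds $\lambda$ at $X(t)$ and is a nonconstant harmonic function. The support of the integrand shrinks to $c$. Hence $\E(\gamma_*)>0$.

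\step{Step 2. Existence of such a particle.}
Suppose instead that all these limits are at most $\Phi_T(c)$. Let $\psi$ be the smooth solution of
\[
\partial_t\psi+\tfrac12|\nabla\psi|^2=0,\qquad \psi(T)=\Phi_T,
\]
defined near $\gamma_*$ for $t$ close to $T$. Along its characteristics, $\Delta\psi$ has derivative $-|\nabla^2\psi|^2$ and terminal value zero. So $\Delta\psi\ge0$.

Put $u=\Phi-\psi$, and fix a small solid torus $\mathcal T'$ about $\gamma_*$. Along particles on the cavities, $u$ has derivative $\frac12|v-\nabla\psi|^2$ and a nonpositive limit. Hence $u\le0$ there. For late $t$, the characteristics of $\psi$ that start on $\partial\mathcal T'$ remain in the fluid and away from $\gamma_*$. Along them $u$ has derivative $-p-\frac12|v-\nabla\psi|^2$ and limit zero. Hence $u\ge0$ on $\partial\mathcal T'$.

Let $\Sigma$ be the boundary of the cavities. Let $u_c$ be harmonic in $\Omega_t\cap\mathcal T'$, equal to one on $\Sigma$ and to zero on $\partial\mathcal T'$. Its outward normal derivative is nonnegative on $\Sigma$ and nonpositive on $\partial\mathcal T'$. Green's identity gives
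\[
\int_\Sigma\partial_nu\,dS=\int_{\Omega_t\cap\mathcal T'}u_c\,\Delta u+\int_{\Sigma\cup\partial\mathcal T'}u\,\partial_nu_c\,dS\le0 .
\]
Also $\int_\Sigma\partial_n\psi\,dS\le0$, since $n$ points into the cavities and $\Delta\psi\ge0$. Adding the two inequalities gives $q\le0$ at all late times. The cavity volume is then positive and nondecreasing, which contradicts its convergence to zero. Step 1 therefore applies, and the proof of Theorem~\ref{main} is complete.
\end{proof}

\end{document}
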